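\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hI}{\widehat{\mathfrak{I}}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\SF}{\mathrm{SF}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lt}{\mathbin{\triangleleft}}
\newcommand{\rt}{\mathbin{\triangleright}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inv}{inv}

\title{The group of almost $\iota$-complexes is free abelian}
\author{Claude}
\date{Autonomous unpublished manuscript}

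\begin{document}

\begin{abstract}
It is shown that every nontrivial almost local equivalence class is detected by a homomorphism to $\Z$, and that the group $\hI$ of almost $\iota$-complexes is isomorphic to $\Z^\infty$. As a consequence, the quotient of $\Theta^3_\Z$ by the span of the Seifert fibered spheres has a $\Z^\infty$ summand. The same method shows that the knot concordance group modulo $\varepsilon$-equivalence is free abelian.
\end{abstract}

\maketitle

\section{Introduction}

It is not known whether the integer homology cobordism group $\Theta^3_\Z$ is free abelian modulo torsion \cite{Hom22}. Fr{\o}yshov showed that it has a $\Z$ summand \cite{Fro}. Dai, Hom, Stoffregen and Truong found a $\Z^\infty$ summand \cite{DHST} using involutive Heegaard Floer homology \cite{HM, HMZ}. They constructed a totally ordered abelian group $\hI$ of almost $\iota$-complexes and a homomorphism $\hh : \Theta^3_\Z \to \hI$, and they described $\hI$ as a set.

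\begin{thm}[\cite{DHST}, Theorems 4.6 and 6.2] \label{thm:standard}
Each class $g \in \hI$ contains a unique standard complex $\C(a_1, b_2, \dots, a_{2n-1}, b_{2n})$, with $a_i \in \{+,-\}$ and $b_i \in \Z \setminus \{0\}$.
\end{thm}

The integer $n$ will be called the \emph{length} $\ell(g)$. Two kinds of signed counts of the parameters are known to be additive.

\begin{thm}[\cite{DHST}, Theorem 7.18; \cite{Ros}] \label{thm:known}
The maps $\phi_k = \#\{b_i = k\} - \#\{b_i = -k\}$ for $k \geq 1$ and $P_\omega = \#\{a_i = +\} - \#\{a_i = -\}$ are homomorphisms $\hI \to \Z$.
\end{thm}

The homomorphism $P_\omega$ is due to Rostovtsev, who also showed that it is independent of the $\phi_k$. These counts ignore the order of the parameters, so they are far from determining a class. The group structure of $\hI$ was left open in \cite{DHST}, and Theorem~\ref{thm:known} does not rule out, for instance, a copy of $\mathbb{Q}$ in the common kernel. Here it is proven that homomorphisms to $\Z$ detect everything.

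\begin{thm} \label{thm:separate}
For every nonzero $g \in \hI$ there is a homomorphism $f : \hI \to \Z$ such that $f(g) \neq 0$ and $|f(c)| \leq \ell(c)$ for all $c \in \hI$.
\end{thm}

\begin{thm} \label{thm:free}
The group $\hI$ is isomorphic to $\Z^\infty = \bigoplus_{\mathbb{N}} \Z$. Each of its Archimedean quotients is infinite cyclic.
\end{thm}

The Archimedean quotient at $g \neq 0$ is $G_g / G_g^-$, where $G_g$ consists of the $c$ with $|c| \leq k|g|$ for some $k \geq 1$, and $G^-_g$ of the $c$ with $k|c| < |g|$ for all $k \geq 1$. The bound in Theorem~\ref{thm:separate} is sharp at every length, since the $k$th multiple of $\C(-,1)$ has length $k$ \cite[Theorem 8.1]{DHST}.

\begin{cor} \label{cor:theta}
There is a splitting $\Theta^3_\Z \cong \ker \hh \oplus \Z^\infty$. If $\hh(Y) \neq 0$, then some homomorphism $\Theta^3_\Z \to \Z$ is nonzero on $Y$, and $[Y]$ is not divisible by any integer greater than $\frac12 (\dim \widehat{HF}(Y) - 1)$.
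\end{cor}

Let $\Theta_\SF \subset \Theta^3_\Z$ be the subgroup generated by Seifert fibered spheres. Hendricks, Hom, Stoffregen and Zemke found a $\Z^\infty$ subgroup of $\Theta^3_\Z / \Theta_\SF$ \cite{HHSZ}. The only combinations of the maps in Theorem~\ref{thm:known} that vanish on $\Theta_\SF$ are the multiples of $P_\omega + \sum_k \phi_k$. The next result therefore gives infinitely many independent new homomorphisms on $\Theta^3_\Z$ itself.

\begin{cor} \label{cor:seifert}
The quotient $\Theta^3_\Z / \Theta_\SF$ has a $\Z^\infty$ summand.
\end{cor}

The proof applies equally to the group $\mathfrak{C}$ of knot-like complexes from \cite{DHST21}. This contains Hom's group $\mathcal{CFK}$, the smooth concordance group modulo the knots with $\varepsilon = 0$ \cite{Hom15}. Infinite-rank summands of $\mathfrak{C}$ and $\mathcal{CFK}$ are known \cite{Hom15, DHST21}, and Lipshitz has recently obtained analogous summands for Khovanov homology \cite{Lip}.

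\begin{thm} \label{thm:knots}
The groups $\mathfrak{C}$ and $\mathcal{CFK}$ are isomorphic to $\Z^\infty$. If $\varepsilon(K) \neq 0$, then some concordance homomorphism to $\Z$ is nonzero on $K$, and $[K]$ is not divisible by any integer greater than $\frac12(\dim \widehat{HFK}(K) - 1)$.
\end{thm}

In \cite{Ros} a standard complex is drawn as an arc that runs from one puncture to another, turning back at each arrow. The idea here is to pull finitely many such arcs straight at the same time, by operations that respect tensor products. Each operation pushes a left turn past a right turn and records some integers. When no turns remain, these integers determine the class, and they add under tensor product. A diagonal argument then gives homomorphisms on all of $\hI$. This argument does not give closed formulas for them or an explicit basis of $\hI$, and it says nothing about $\ker \hh$.

Several ingredients are borrowed. The use of linear relations goes back to Gelfand and Ponomarev \cite{GP}. The vector bundle in Lemma~\ref{lem:pencil} comes from the Bernstein--Gelfand--Gelfand correspondence for $\mathbb{P}^1$ \cite{BGG}. The twisted product in that lemma is the usual cup product for the group $\Z/2$, and it plays the role of the twisted bimodule in \cite[Section 4.1]{Ros}. Proposition~\ref{prop:exchange} is modelled on restricting a module for a dihedral $2$-group to two Klein four subgroups; compare \cite{Arc}.

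\subsection*{Organization}
Section~\ref{sec:prelim} reviews almost $\iota$-complexes and introduces layered complexes. The straightening procedure is carried out in section~\ref{sec:straight}. The results above are deduced in section~\ref{sec:homs}.

\section{Preliminaries} \label{sec:prelim}

Throughout, $\F = \Z/2$, and vector spaces are finite dimensional unless they are polynomial modules. A \emph{differential} is an endomorphism with square zero.

\subsection{Almost $\iota$-complexes}

An almost $\iota$-complex $\C$ consists of a finitely generated free graded complex $C$ over $\F[U]$ and a grading preserving endomorphism $\bar\iota$ which, modulo $U$, is a chain map and a homotopy involution. The module $H_*(C)/\text{torsion}$ is required to have rank one. As in \cite{DHST}, its generator is normalized to lie in grading zero. A \emph{local map} is a grading preserving chain map that commutes with $\bar\iota$ up to homotopy modulo $U$ and induces an isomorphism on $U^{-1}H_*$. Write $\C \leq \C'$ if there is a local map $\C \to \C'$. The equivalence classes of this preorder form the group $\hI$ under tensor product, with inverses given by duals.

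The complex is \emph{reduced} if $\partial \equiv 0 \bmod U$. In that case $\omega = 1 + \bar\iota$ is a differential on $C/UC$, and local maps between reduced complexes commute with it. A standard complex of length $n$ is reduced, with generators $T_0, \dots, T_{2n}$. For odd $i$, the generators $T_{i-1}$ and $T_i$ are joined by an $\omega$ arrow. For even $i$, they are joined by a $\partial$ arrow with coefficient $U^{|b_i|}$. The arrow points towards $T_{i-1}$ when the $i$th parameter is positive, and towards $T_i$ otherwise. In particular, $\omega$ has rank $n$ and one-dimensional homology on $C/UC$.

\subsection{Filtrations and spectral sequences}

For $\epsilon \in \F$, the \emph{$\epsilon$-product} of differentials $\delta$ on $V$ and $\delta'$ on $V'$ is the differential
$$\delta \otimes 1 + 1 \otimes \delta' + \epsilon\, \delta \otimes \delta'$$
on $V \otimes V'$. For both values of $\epsilon$, the K\"unneth map $[v] \otimes [v'] \mapsto [v \otimes v']$ is an isomorphism on homology. This is seen by splitting $V$ and $V'$ into pieces of dimension one and two.

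Let $A$ be a totally ordered abelian group. A \emph{filtration} of $V$ over $A$ is a family of subspaces $F^d$, $d \in A$, that has an \emph{adapted basis}. This is a basis with degrees $|v| \in A$ such that $F^d$ is spanned by the basis vectors with $|v| \geq d$. Put $\gr^d V = F^d / F^{>d}$. Degrees add in tensor products and change sign in duals. Subspaces, quotients and graded spaces are filtered in the usual way.

Any two filtrations $F, G$ of $V$ have a common adapted basis, and
\begin{equation} \label{eq:bigraded}
W^{d,e} = \frac{F^d \cap G^e}{F^{>d} \cap G^e + F^d \cap G^{>e}}
\end{equation}
is naturally both $\gr^e_G \gr^d_F V$ and $\gr^d_F \gr^e_G V$. If $\tilde V$ is another filtered space with $\gr \tilde V = \gr_F V$, then $G$ \emph{refines} the filtration of $\tilde V$: the term of index $(d,e)$ is the preimage in $F^d \tilde V$ of $G^e \gr^d_F V$. The pairs $(d,e)$ are ordered lexicographically, and the associated graded space is $W = \bigoplus W^{d,e}$. Products of adapted bases show that these constructions commute with tensor products. They also commute with duals.

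\begin{lem} \label{lem:ss}
Let $\delta$ be a differential on a filtered space $V$, not necessarily preserving the filtration. There are graded spaces $E_j$ with differentials $\delta_j$ of degree $j$, for $j \in A$, which are natural for filtered chain maps and have the following properties.
\begin{enumerate}[\rm (a)]
\item The sum of the ranks of the $\delta_j$ is $\rk \delta$. If $\delta_j = 0$ outside $j_1 < \dots < j_p$, then the same holds for $V^*$, and
$$E_{j_1} = \gr V, \qquad E_{j_{i+1}} = H(E_{j_i}), \qquad H(E_{j_p}) = \gr H(V).$$
\item For a $0$-product, each page is the $0$-product of the pages of the factors.
\item If $\delta$ preserves the filtration, then $\delta_j = 0$ for $j < 0$. For a $1$-product of two such differentials, $E_0$ is the $1$-product of the pages of the factors, and $E_j$ is their $0$-product for $j > 0$.
\end{enumerate}
In {\rm (b)} and {\rm (c)}, the K\"unneth map is an isomorphism of filtered spaces.
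\end{lem}

\begin{proof}
Let $E_j^d$ be the image of $F^d \cap \delta^{-1} F^{d+j}$ in $\gr^d V$ modulo the image of $F^d \cap \delta F^{>d-j}$, and let $\delta_j$ be induced by $\delta$. The space $\im \delta$ is filtered both as a subspace and as a quotient of $V$. Choose a basis $\{e_i'\}$ adapted to both filtrations, and lift each $e'_i$ to an element $e_i \in V$ whose degree is the quotient degree of $e_i'$. Extend $\{e_i'\}$ to an adapted basis of $\ker \delta$. Together with the $e_i$, this gives an adapted basis of $V$ in which $\delta e_i = e_i'$. A basis of $E_j$ is obtained by discarding the pairs with $|e_i'| - |e_i| < j$, and $\delta_j$ matches the pairs with $|e_i'| - |e_i| = j$. This proves (a).

For (b) and (c), let $v \in F^d$ and $v' \in F^{d'}$ satisfy $\delta v \in F^{d+j}$ and $\delta' v' \in F^{d'+j}$. The differential of $v \otimes v'$ is given by the Leibniz rule, with the extra term $\delta v \otimes \delta' v' \in F^{d+d'+2j}$ in case (c). This term vanishes in $\gr^{d+d'+j}$ when $j > 0$. So if $[v] \otimes [v'] \mapsto [v \otimes v']$ identifies the $j$th pages, then it identifies their differentials as stated, and hence it identifies their homologies. Only finitely many $j$ matter, so the claim follows by induction starting from $\gr (V \otimes V')$. On the last page it says that the filtered K\"unneth map is an isomorphism on associated graded spaces.
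\end{proof}

The Bockstein spectral sequence will also be used. Let $D$ be a differential on a finitely generated free $\F[t]$-module $C$. The first page is $E_1 = H(C/tC)$, and $d_r[v] = [v']$ whenever $Dv = t^r v'$. The last page is $E_\infty = (H(C)/\text{torsion}) \otimes_{\F[t]} \F$, where $t$ acts on $\F$ by zero. The pages are natural, and they commute with duals and with tensor products over $\F[t]$.

\subsection{Layered complexes}

\begin{define}
A \emph{layer} from $V$ to $V'$ is one of the following.
\begin{enumerate}[$\bullet$]
\item A \emph{left turn} $V \lt V'$ is a differential $x$ on $V'$ with an identification $V = H(V', x)$.
\item A \emph{right turn} $V \rt_\epsilon V'$, where $\epsilon \in \F$, is a differential $y$ on $V$ with an identification $V' = H(V,y)$.
\item A \emph{straight layer} $V \mid V'$ depends on a finite set $S$ with two linear orders. These give two lexicographic orders $\leq_L$ and $\leq_R$ on $\Z^S$. The layer is a filtration of $V$ over $(\Z^S, \leq_L)$, a filtration of $V'$ over $(\Z^S, \leq_R)$, and an identification $\gr V = \gr V'$ of $\Z^S$-graded spaces.
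\end{enumerate}
A \emph{segment} is a sequence $V_0, \dots, V_m$ with a layer from each space to the next. Its \emph{type} records the kind of each layer, including $\epsilon$ and the two orders on $S$. A \emph{layered complex} is a segment with $\dim V_0 = \dim V_m = 1$.
\end{define}

A \emph{morphism} between segments of the same type is a sequence of linear maps that commute with the differentials, preserve the filtrations, and respect all the identifications. Duals and tensor products are formed layer by layer, with the $0$-product in a left turn and the $\epsilon$-product in $\rt_\epsilon$. In the unit $\one$, every space is $\F$, and all differentials and degrees are zero. There is a canonical isomorphism $(M \otimes N)^* \cong M^* \otimes N^*$. Evaluation $M \otimes M^* \to \one$ is a morphism, and so is its dual.

A morphism of layered complexes is \emph{local} if it is nonzero on $V_0$. As before, write $M \leq N$ if there is a local morphism $M \to N$. The equivalence classes of a given type $\tau$ form a partially ordered abelian group $\Gamma(\tau)$, in which $-[M] = [M^*]$.

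\begin{lem} \label{lem:alternative}
For a layered complex $M$, exactly one of the following holds:
\begin{enumerate}[\rm (a)]
\item there is a local morphism $M \to \one$;
\item there is a local morphism $\one \to M$ that is zero on the last space.
\end{enumerate}
Hence $\Gamma(\tau)$ is totally ordered, and {\rm (b)} is equivalent to $[M] > 0$.
\end{lem}

\begin{proof}
The morphisms from $\one$ to the $i$th layer form a subspace $R_i \subset V_{i-1} \oplus V_i$. For a turn, it consists of the pairs formed by a cycle and its homology class. For a straight layer, it consists of the pairs in $F^0 \oplus F^0$ that agree in $\gr^0$. In each case the morphisms from the layer to $\one$ form exactly the annihilator $R_i^\perp$.

The annihilator of a composite of linear relations is the composite of their annihilators. Indeed, suppose $(\varphi, \chi)$ annihilates the composite of $R_1$ and $R_2$. The functional $(u,v,v',w) \mapsto \varphi(u) + \chi(w)$ on $R_1 \oplus R_2$ vanishes when $v = v'$, so it equals $\psi(v+v')$ for some $\psi$. Then $(\varphi, \psi) \in R_1^\perp$ and $(\psi, \chi) \in R_2^\perp$. The other inclusion is clear.

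Let $R \subset V_0 \oplus V_m = \F^2$ be the composite of all the $R_i$. Condition (b) says that $(1,0) \in R$. Condition (a) says that some element of $R^\perp$ is nonzero on $(1,0)$.
\end{proof}

\begin{lem} \label{lem:functor}
Let $\D$ be a full subcategory of the layered complexes of type $\tau$ that contains $\one$ and is closed under duals and tensor products. Let $\rho$ be a functor from $\D$ to layered complexes of type $\tau'$ that changes neither the two end spaces nor the maps on them. Suppose that $\rho(\one) = \one$ and $[\rho(M \otimes N)] = [\rho(M)] + [\rho(N)]$. Then $\rho$ induces an order preserving embedding into $\Gamma(\tau')$ of the subgroup represented by $\D$.
\end{lem}

\begin{proof}
Since $\rho$ preserves local morphisms, it induces an order preserving homomorphism. It also preserves condition (b) of Lemma~\ref{lem:alternative}, so it sends positive classes to positive classes.
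\end{proof}

\section{Straightening layered complexes} \label{sec:straight}

The goal of this section is the following theorem.

\begin{thm} \label{thm:straighten}
For any $g_1, \dots, g_r \in \hI$, there is an order preserving embedding of $\langle g_1, \dots, g_r \rangle$ into a lexicographically ordered group $\Z^k$, under which every coordinate of $g_i$ has absolute value at most $\ell(g_i)$.
\end{thm}

The \emph{rank} of a turn is the rank of its differential. The \emph{size} $\|M\|$ of a layered complex is the maximum of three numbers: the total rank of its left turns, the total rank of its right turns, and the largest absolute value of a coordinate of a degree that occurs in one of its straight layers.

A \emph{list} $\mathbf{M} = (M_1, \dots, M_r)$ consists of layered complexes of one type. The \emph{weight} of a turn in the list is the sum of its ranks in $M_1, \dots, M_r$. The \emph{inversion number} is
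$$\inv(\mathbf{M}) = \sum \text{weight}(p) \cdot \text{weight}(q),$$
where the sum is over all pairs of a left turn $p$ and a right turn $q$ such that $p$ comes before $q$.

\begin{define}
A list $\mathbf{M}$ \emph{simplifies} to a list $\mathbf{M}'$, possibly of another type, if $\|M_i'\| \leq \|M_i\|$ for all $i$ and $[M_i] \mapsto [M_i']$ extends to an isomorphism between the ordered groups generated by the two lists.
\end{define}

For example, deleting a turn of weight zero is a simplification, by Lemma~\ref{lem:functor}.

\subsection{Realizing almost $\iota$-complexes as layered complexes}

\begin{lem} \label{lem:realize}
For any $g_1, \dots, g_r \in \hI$, there is a list $\mathbf{M}$ with $\|M_i\| = \ell(g_i)$ such that $g_i \mapsto [M_i]$ extends to an order preserving embedding of $\langle g_1, \dots, g_r\rangle$.
\end{lem}

\begin{proof}
Choose $N$ at least as large as every $|b_j|$ in the standard representatives of the $g_i$. Consider the reduced almost $\iota$-complexes $\C$ for which $H(C/UC, \omega)$ is one-dimensional and the Bockstein differentials $d_j$ of $C$ vanish for $j > N$. This class contains those representatives and is closed under duals and tensor products. For such a complex, let $M(\C)$ be
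$$E_{N+1} \lt E_N \lt \cdots \lt E_1 = C/UC \rt_1 H(C/UC, \omega).$$
Since $1 + \bar\iota \otimes \bar\iota$ is the $1$-product of the maps $\omega$, this construction preserves tensor products. A local map induces an isomorphism on $H_*(C)/\text{torsion}$, by the grading normalization, so it induces a local morphism. This gives an order preserving homomorphism, and a standard complex of length $n$ goes to a layered complex of size $n$.

Suppose $[M(\C)] \geq 0$. Then some $v \in C/UC$ has $\omega v = 0$ and survives to the generator of $E_\infty$. Thus $v$ lifts to a cycle of $C$. The component of this cycle in grading zero generates $H_*(C)/\text{torsion}$ and is killed by $\omega$ modulo $U$. It defines a local map from the trivial complex to $\C$. Applying this to both $\C$ and its dual proves injectivity.
\end{proof}

\subsection{Clearing straight layers}

The next two lemmas bring a left turn next to a right turn.

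\begin{lem} \label{lem:merge}
A list with two adjacent straight layers simplifies to a list in which they are replaced by one straight layer.
\end{lem}

\begin{proof}
Write the layers as $V \mid V' \mid V''$, with index sets $S$ and $T$. They give two filtrations $F, G$ of $V'$, and hence the bigraded space $W$ of \eqref{eq:bigraded}. Refine the filtration of $V$ by $G$, and refine the filtration of $V''$ by $F$. Both refinements have associated graded space $W$, so they form a straight layer $V \mid V''$ with index set $S \sqcup T$. Its left order puts $S$ before $T$ and uses the left orders on both. Its right order puts $T$ before $S$ and uses the right orders. The construction is natural and preserves tensor products, so Lemma~\ref{lem:functor} applies. Each new degree is a pair of old degrees, so sizes do not change.
\end{proof}

\begin{lem} \label{lem:clear}
A list containing a segment $V_0 \lt V_1 \mid V_2 \rt_\epsilon V_3$ simplifies to one in which this segment is replaced by a segment of the form
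\begin{equation} \label{eq:clear}
V_0 \mid \gr V_0 \lt \cdots \lt W \rt \cdots \rt \gr V_3 \mid V_3.
\end{equation}
The total weight of the left turns is unchanged, as is that of the right turns.
\end{lem}

\begin{proof}
Let $x$ and $y$ be the differentials on $V_1$ and $V_2$. First suppose $\epsilon = 0$, and put $W = \gr V_1 = \gr V_2$. Lemma~\ref{lem:ss}, applied to $x$ and to $y$, gives spectral sequences from $W$ to $\gr V_0$ and from $W$ to $\gr V_3$. Their pages are the turns in \eqref{eq:clear}, and all the right turns are $\rt_0$. Each outer layer joins a filtered space to its own associated graded space, with the same order on both sides.

Now suppose $\epsilon = 1$. The filtration has to be modified before Lemma~\ref{lem:ss}(c) applies. Let $F$ be the filtration of $V_2$, let $\iota = 1 + y$, and put $G = \iota F$. Form $W$ from $F$ and $G$ as in \eqref{eq:bigraded}. Refine the filtration of $V_1$ by $G$, so that $\gr V_1 = W$. Give $V_2$ the filtration
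$$\Phi^c = \sum_{d + e \geq c} F^d \cap G^e.$$
A basis adapted to $F$ and $G$ shows that $\gr^c_\Phi V_2 = \bigoplus_{d+e=c} W^{d,e}$ naturally. The involution of a $1$-product is $\iota \otimes \iota$, so $G$, $W$ and $\Phi$ are all compatible with tensor products. Since $\iota$ exchanges $F$ and $G$, it preserves $\Phi$.

Apply Lemma~\ref{lem:ss} to $x$ with the refined filtration and to $y$ with $\Phi$. Both spectral sequences start at $W$, so they give \eqref{eq:clear} again. The first right turn, which is the page $E_0$, is $\rt_1$, and the others are $\rt_0$. Since $\iota$ exchanges $W^{d,e}$ with $W^{e,d}$, the homology of $(W,y)$ comes from the spaces $W^{d,d}$. Every degree in $V_3$ is therefore twice a degree that occurred before. Divide these degrees by two.

In both cases, fix finite sets containing the indices of the nonzero $\delta_j$ for all members of the list, and include one turn for each index. Let $\D$ consist of the complexes whose $\delta_j$ vanish outside these sets. By Lemma~\ref{lem:ss}, $\D$ is closed under duals and tensor products, and the construction is a functor on $\D$ that preserves tensor products. So Lemma~\ref{lem:functor} applies. The total ranks are unchanged by Lemma~\ref{lem:ss}(a), and every coordinate of a new degree is a coordinate of an old one.
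\end{proof}

\subsection{Commuting differentials}

Fix $\epsilon \in \F$. In this subsection $V$ carries two commuting differentials $a$ and $b$. A tensor product of such spaces carries the $0$-product of the maps $a$ and the $\epsilon$-product of the maps $b$.

\begin{lem} \label{lem:pencil}
Let $R$ be the rank of $a + tb$ over $\F(t)$. For all sufficiently large $N$ there is a segment $B(V)$, natural in $V$, of the form
$$H(V,a) = E_1 \rt_\epsilon E_2 \rt_0 \cdots \rt_0 E_{N+1} \mid E'_{N+1} \lt \cdots \lt E'_1 = H(V,b).$$
It has the following properties.
\begin{enumerate}[\rm (a)]
\item The right turns have total rank $R - \rk a$, and the left turns have total rank $R - \rk b$.
\item If $N$ is large enough for $V$ and $V'$, then it is large enough for $V^*$ and $V \otimes V'$. There are an isomorphism $B(V^*) \cong B(V)^*$ and a morphism $B(V) \otimes B(V') \to B(V \otimes V')$, which are the canonical isomorphisms on both ends.
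\item The straight layer is indexed by $\Z$, and its degrees have absolute value at most $\min(\rk a, \rk b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D = a + tb$ and $s = t^{-1}$. Let $E_r$ and $E_r'$ be the Bockstein spectral sequences of $(V[t], D)$ and $(V[s], sD)$. Note that $sD = b + sa$. Take $N$ so large that both have degenerated at page $N+1$. Their pages are the turns of $B(V)$. Both last pages have dimension $\dim V - 2R$, which gives (a).

\emph{The straight layer.} Let $H$ be $H(V[t,t^{-1}], D)$ modulo torsion. Let $H_0$ and $H_\infty$ be the images in $H$ of the cycles in $V[t]$ and in $V[s]$. Then
$$E_{N+1} = H_0/tH_0, \qquad E'_{N+1} = H_\infty/sH_\infty.$$
The two lattices define a vector bundle on $\mathbb{P}^1$. The Birkhoff--Grothendieck theorem, which holds over any field \cite{HaM}, gives a basis $\{e_i\}$ of $H_0$ and integers $n_i$ such that $\{t^{n_i} e_i\}$ is a basis of $H_\infty$. Filter $E_{N+1}$ and $E'_{N+1}$ by giving both $e_i$ and $t^{n_i}e_i$ degree $n_i$, and identify these two vectors in the associated graded spaces.

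A bundle map is an $\F[t,t^{-1}]$-linear map respecting both lattices. It sends $e_i$ to $\sum_j p_{ij}(t) \tilde e_j$, where $p_{ij}$ is a polynomial of degree at most $\tilde n_j - n_i$. It is therefore filtered on both fibers. On both associated graded spaces it is given by the constants $p_{ij}$ with $\tilde n_j = n_i$. So bundle maps induce morphisms of straight layers. In particular, the layer is independent of the basis and natural in $V$. Duals and tensor products of bundles give duals and tensor products of layers.

\emph{Duals.} The complexes $V^*[t]$ and $V^*[s]$ are dual to $V[t]$ and $V[s]$. Over a principal ideal domain, homology modulo torsion commutes with duals. Hence the pages and the bundle of $V^*$ are dual to those of $V$, and $B(V^*) \cong B(V)^*$.

\emph{Products.} Put $\iota = 1 + \epsilon b$, so that $b$ acts on $V \otimes V'$ as $b \otimes \iota + 1 \otimes b$. For Laurent polynomials $v = \sum t^i v_i$ and $w = \sum t^j w_j$ with coefficients in $V$ and $V'$, define
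$$v \smile w = \sum_{i,j} t^{i+j}\, v_i \otimes \iota^i w_j.$$
Since $\iota$ is an involution commuting with $a$ and $b$, expanding gives
\begin{gather*}
D(v \smile w) = Dv \smile w + v \smile Dw, \\
v \smile tw = t(v \smile w), \qquad tv \smile w = t(v \smile \iota w).
\end{gather*}

Let $v, w$ be polynomials in $t$ with $Dv = t^r v'$ and $Dw = t^r w'$, where $r \geq 1$. Then $v \smile w$ has constant term $v_0 \otimes w_0$, and
$$D(v \smile w) = t^r (v' \smile \iota^r w + v \smile w').$$
The map $\iota$ acts on $E_1$ as $1 + \epsilon d_1$, so it acts trivially on all later pages. By induction on $r$ and the K\"unneth formula, $E_r(V \otimes V')$ is the $\epsilon$-product of the pages of the factors for $r = 1$, and their $0$-product for $r > 1$.

Next let $v, w$ be polynomials in $s$ with $sDv = s^r v'$ and $sDw = s^r w'$. Then
$$sD(v \smile w) = s^r(v' \smile \iota^{r-1} w + v \smile w').$$
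Here $bw_0 = 0$, so $\iota w_0 = w_0$. The same induction shows that $E'_r(V \otimes V')$ is the $0$-product for all $r$. In particular, $N$ is large enough for $V \otimes V'$.

Finally, differentiating an equation $Dw = 0$ with respect to $t$ gives $bw = D(dw/dt)$. So $\iota$ acts trivially on $H$, and $\smile$ induces an $\F[t,t^{-1}]$-bilinear product on the modules $H$. This product respects both lattices, so it is a bundle map from the tensor product of the bundles of $V$ and $V'$ to the bundle of $V \otimes V'$. On the two fibers it is given by the identifications of the last pages just obtained. This completes the morphism in (b).

\emph{Degrees.} Every minor of $a + tb$ has degree at most $\beta = \rk b$ in $t$. By Cramer's rule, the kernel of $D$ over $\F(t)$ is spanned by polynomial vectors of degree at most $\beta$. Their classes lie in $H_0 \cap t^\beta H_\infty$ and span $H \otimes \F(t)$. This forces $n_i + \beta \geq 0$ for all $i$. Exchanging $(a,t)$ with $(b,s)$ does not change the $n_i$, so $n_i \geq -\rk a$ as well. Passing to $V^*$ changes the signs of the $n_i$, which gives the upper bounds in (c).
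\end{proof}

Suppose a functor $\rho$ is obtained by inserting segments $B(V)$ into layered complexes. Part (b) gives $[\rho(M)] + [\rho(M')] \leq [\rho(M \otimes M')]$ and $[\rho(M^*)] = -[\rho(M)]$. The same inequality for $M^*$ and $M'^*$ is the reverse inequality. Hence $\rho$ is additive in the sense of Lemma~\ref{lem:functor}.

\subsection{Exchanging a left turn and a right turn}

The differentials of two adjacent turns need not commute. In that case a power of their commutator supplies a third differential that commutes with both.

\begin{lem} \label{lem:zeta}
Let $x, y$ be differentials on $V$, and put $z = xy + yx$ and $\iota = 1 + \epsilon y$. Suppose that $z^{2n} = 0$, where $n \geq 1$ is a power of two, and let $\zeta = (z\iota)^n$.
\begin{enumerate}[\rm (a)]
\item The map $\zeta$ is a differential that commutes with $x$ and $y$, and $\rk \zeta = \rk z^n$.
\item Give the tensor product of two such spaces the $0$-product of the maps $x$ and the $\epsilon$-product of the maps $y$. Then it also satisfies $z^{2n} = 0$, and its $\zeta$ is the $0$-product of the maps $\zeta$.
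\item Over $\F(t)$,
$$\rk(x + t\zeta) \leq \rk x + \tfrac12 \rk \zeta, \qquad \rk(y + t\zeta) \leq \rk y + \tfrac12 \rk \zeta.$$
\end{enumerate}
\end{lem}

\begin{proof}
The map $z$ commutes with $x$ and $y$, because $xz = xyx = zx$ and $yz = yxy = zy$. Thus $\zeta = z^n$ unless $\epsilon = n = 1$. In that case $\zeta = z + yz$, and its commutator with $x$ is $z^2 = 0$. This gives (a).

Put $u = z\iota$. If $\epsilon = 0$, then $u = xy + yx$. If $\epsilon = 1$, then $u = x + \iota x \iota$. In either case $u$ acts on a tensor product as $u \otimes 1 + 1 \otimes u$. Since the characteristic is two, the same rule holds for $u^n = \zeta$ and for $u^{2n} = z^{2n}$. This gives (b).

For (c), put $\kappa = yz^{n-1}$. Then $\kappa^2 = 0$, so $1 + t\kappa$ is invertible, and
$$(1 + t\kappa)\, x\, (1 + t\kappa) = x + tz^n + t^2 y z^{2n-1}.$$
So $x + t\zeta$ differs from a conjugate of $x$ by a scalar multiple of $yz^{2n-1}$. This includes the case $\epsilon = n = 1$, where $\zeta = z^n + yz^{2n-1}$. The image of $yz^{2n-1}$ lies in $y(\im \zeta)$. This space has dimension at most $\frac12 \rk \zeta$, because $y$ is a differential on $\im \zeta$. The first inequality follows.

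The same argument with $x$ and $y$ exchanged gives $\rk(y + tz^n) \leq \rk y + \frac12 \rk \zeta$. This is the second inequality unless $\epsilon = n = 1$. In that case $y + t\zeta = (y + tz)(1 + tz)$, and the inequality follows again.
\end{proof}

\begin{prop} \label{prop:exchange}
If a list contains adjacent turns $H(V,x) \lt V \rt_\epsilon H(V,y)$, both of nonzero weight, then it simplifies to a list with smaller inversion number.
\end{prop}

\begin{proof}
Let $\alpha$ and $\beta$ be the weights of the two turns. The inversion number drops if they are replaced by a segment whose left turns have total weight at most $\alpha$, whose right turns have total weight at most $\beta$, and whose own inversion number is less than $\alpha\beta$. There are three cases, according to the behavior of $z = xy + yx$.

\emph{Case 1: $z$ is not nilpotent on some member of the list.} In that member, split $V$ into the part on which $z$ is nilpotent and the part on which it is invertible. Both parts are preserved by $x$ and $y$. The map $z$ is null-homotopic for both differentials, so the invertible part is acyclic for both. Discard it. Inclusion and projection show that the class is unchanged, and the ranks of $x$ and $y$ both drop.

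\emph{Case 2: $z = 0$ on every member.} This condition is preserved by duals and tensor products, since $z\iota$ obeys the Leibniz rule as in the proof of Lemma~\ref{lem:zeta}(b). Choose $N$ large enough for the whole list, and replace the two turns by the segment $B(V)$ for $(a,b) = (x,y)$. By Lemma~\ref{lem:pencil} and the paragraph after it, Lemma~\ref{lem:functor} applies to the complexes for which $z = 0$ and this $N$ is large enough.

Since $R \leq \rk x + \rk y$, the new left turns have total rank at most $\rk x$, and the new right turns have total rank at most $\rk y$. The new degrees are bounded by $\rk x$. So sizes do not increase. The new segment has no inversions.

\emph{Case 3: $z$ is nilpotent on every member and nonzero on some member.} Choose a power of two $n$ such that $z^{2n} = 0$ on every member and $z^n \neq 0$ on some member. Let $\zeta$ be as in Lemma~\ref{lem:zeta}. Replace the two turns by the concatenation
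$$\underbrace{H(V,x) \rt \cdots \mid \cdots \lt H(V,\zeta)}_{(a,b) = (x,\zeta)} \qquad \underbrace{H(V,\zeta) \rt \cdots \mid \cdots \lt H(V,y)}_{(a,b) = (\zeta,y)}$$
of two segments from Lemma~\ref{lem:pencil}. The first is formed with parameter $0$ and the second with parameter $\epsilon$. Choose $N$ large enough for both segments and the whole list. By Lemmas~\ref{lem:pencil} and~\ref{lem:zeta}, the complexes for which $z^{2n} = 0$ and this $N$ is large enough are closed under duals and tensor products, and Lemma~\ref{lem:functor} applies to them.

Put $R_x = \rk(x + t\zeta)$ and $R_y = \rk(y + t\zeta) = \rk(\zeta + ty)$. The new turns come in four blocks. Lemmas~\ref{lem:pencil}(a) and~\ref{lem:zeta}(c) give their total ranks, listed from left to right:
$$
\begin{array}{lll}
\text{right turns:} & R_x - \rk x & \leq \tfrac12 \rk \zeta, \\[2pt]
\text{left turns:} & R_x - \rk \zeta & \leq \rk x - \tfrac12 \rk \zeta, \\[2pt]
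\text{right turns:} & R_y - \rk \zeta & \leq \rk y - \tfrac12 \rk \zeta, \\[2pt]
\text{left turns:} & R_y - \rk y & \leq \tfrac12 \rk \zeta.
\end{array}
$$
So in each member the left turns have total rank at most $\rk x$, and the right turns have total rank at most $\rk y$. The degrees of the two new straight layers are bounded by $\rk x$ and $\rk y$ respectively. Hence sizes do not increase.

The only inversions within the new segment are between the two middle blocks. Let $\gamma > 0$ be the sum of $\rk \zeta$ over the list. These inversions number at most $(\alpha - \gamma/2)(\beta - \gamma/2)$. Both factors are nonnegative, so this is less than $\alpha\beta$.
\end{proof}

\begin{example}
For $\C(+,-1)$ one has $xT_1 = T_2$ and $yT_1 = T_0$, so $z = 0$. In $H$ there is the relation $T_2 = tT_0$, and the complex becomes a straight layer of degree $1$.

For $\C(+,1)$ one has $xT_2 = T_1$ and $yT_1 = T_0$, so $n = 1$ and $\zeta T_2 = T_0$. The pair $(x,\zeta)$ gives degree $1$. For the pair $(\zeta,y)$, the lattices $H_0$ and $H_\infty$ are generated by $T_1 + tT_2$ and $sT_1 + T_2$, which gives degree $-1$. No turns of nonzero rank remain, and the complex has coordinates $(1,-1)$.
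\end{example}

\subsection{Proving the straightening theorem}

\begin{prop} \label{prop:line}
For any list $\mathbf{M}$, there is an order preserving embedding of the group it generates into a lexicographically ordered $\Z^k$, under which every coordinate of $[M_i]$ has absolute value at most $\|M_i\|$.
\end{prop}

\begin{proof}
Induct on $\inv(\mathbf{M})$, deleting turns of weight zero whenever they appear. If $\inv(\mathbf{M}) > 0$, then some left turn is followed by a right turn with only straight layers in between. If there are any such layers, merge them by Lemma~\ref{lem:merge} and clear the result by Lemma~\ref{lem:clear}. This does not change the inversion number, and it produces adjacent turns of nonzero weight. Proposition~\ref{prop:exchange} now lowers the inversion number.

Suppose $\inv(\mathbf{M}) = 0$. Then all right turns come before all left turns. Straight layers preserve dimension, and a one-dimensional space has no nonzero differential. So the first turn cannot be a right turn, and the last turn cannot be a left turn. Therefore there are no turns at all.

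After merging, there is at most one layer, and it is straight. If there is none, the group is trivial. Otherwise each complex is determined by a single degree $d \in \Z^S$, and degrees add under tensor product. A local morphism from degree $d$ to degree $d'$ can exist only if $d \leq_L d'$. If $d = d'$, the identity is such a morphism. If $d <_L d'$, take the identity on the first space and zero on the second. So the degree is an order preserving embedding into $(\Z^S, \leq_L)$. Its coordinates are bounded by the sizes, which never increased.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:straighten}]
Apply Proposition~\ref{prop:line} to the list given by Lemma~\ref{lem:realize}.
\end{proof}

\section{Homomorphisms from $\hI$ to $\Z$} \label{sec:homs}

The embedding in Theorem~\ref{thm:straighten} depends on the whole list, but the bound on the coordinates of $g_i$ depends only on $g_i$. This allows a passage to the limit.

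\subsection{Detecting every class}

\begin{proof}[Proof of Theorem~\ref{thm:separate}]
The group $\hI$ is countable by Theorem~\ref{thm:standard}. Enumerate it as $g_1 = g, g_2, g_3, \dots$. For each $r$, choose an embedding of $\langle g_1, \dots, g_r \rangle$ as in Theorem~\ref{thm:straighten}, and let $f_r$ be the first coordinate that is nonzero on $g$. Then $|f_r(g_i)| \leq \ell(g_i)$ for all $r \geq i$. By a diagonal argument, there is a subsequence along which $f_r(c)$ is eventually constant for every $c \in \hI$. Call this value $f(c)$. Then $f$ is a homomorphism, $f(g) \neq 0$, and $|f(c)| \leq \ell(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Keep the notation above. Let $A_r$ be the subgroup of elements with a nonzero multiple in $\langle g_1, \dots, g_r \rangle$. It is torsion free of finite rank. By Theorem~\ref{thm:separate}, a homomorphism $\hI \to \Z$ can be chosen to lower the rank of any nonzero subgroup of $A_r$ on passing to the kernel. So finitely many homomorphisms embed $A_r$ in some $\Z^k$, and $A_r$ is finitely generated.

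The quotient $A_{r+1}/A_r$ is finitely generated and torsion free, so any basis of $A_r$ extends to a basis of $A_{r+1}$. The union of such bases is a basis of $\hI$. It is infinite, because the classes $X_i = \C(-,i)$ for $i \geq 1$ satisfy $\phi_k(X_i) = \delta_{ik}$.

Now let $c \in G_g$, and let $r$ be large. The coordinates before $f_r$ vanish on $g$, so they vanish on $c$ too. Since the order is lexicographic, $f_r(c) = 0$ exactly when $c \in G_g^-$. Thus the restriction of $f$ to $G_g$ has kernel $G_g^-$, and $G_g / G_g^-$ is a nonzero subgroup of $\Z$.
\end{proof}

\subsection{Homology cobordism}

Two results about Seifert spaces are needed. First, $\hh(\Theta_\SF)$ is the span $\mathfrak{X}$ of the classes $X_i$; see \cite{DS} and \cite[Section 2]{DHST}. Second, the images under $\hh$ of the homology spheres
$$S^3_{+1}(T_{2,3} \mathbin{\#} -2T_{2n,2n+1} \mathbin{\#} T_{2n,4n+1}), \qquad n \geq 3 \text{ odd},$$
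are linearly independent in $\hI/\mathfrak{X}$. This is what is shown in the proof of \cite[Theorem 1.1]{HHSZ}.

\begin{proof}[Proof of Corollary~\ref{cor:theta}]
The image of $\hh$ is a subgroup of a countable free abelian group, and it contains $\mathfrak{X}$. So it is isomorphic to $\Z^\infty$, and the surjection onto it splits.

If $g = \hh(Y) \neq 0$, take $f$ from Theorem~\ref{thm:separate}. Then $f \circ \hh$ is nonzero on $Y$. If $[Y]$ is divisible by $k$, then $k$ divides $f(g)$, so $k \leq \ell(g)$. The standard representative of $g$ is a direct summand of any reduced representative \cite[Sections 3.3 and 3.4]{Ros}. A reduced model of $CF^-(Y)$ has rank $\dim \widehat{HF}(Y)$, so $2\ell(g) + 1 \leq \dim \widehat{HF}(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seifert}]
The map $c \mapsto \sum_k \phi_k(c) X_k$ is a retraction of $\hI$ onto $\mathfrak{X}$. Hence $\hI/\mathfrak{X}$ is isomorphic to a subgroup of $\hI$, and it is free abelian by Theorem~\ref{thm:free}. The image of
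$$\Theta^3_\Z/\Theta_\SF \longrightarrow \hI/\mathfrak{X}$$
is therefore free abelian. It has infinite rank by the result of \cite{HHSZ} above, so it splits off as a $\Z^\infty$ summand.
\end{proof}

\subsection{Knot concordance}

Let $\mathcal{R} = \F[\mathcal{U},\mathcal{V}]/(\mathcal{UV})$. The following definitions are from \cite[Section 3]{DHST21}. A \emph{knot-like complex} is a finitely generated free bigraded complex $C$ over $\mathcal{R}$ such that $H_*(C/\mathcal{U})$ and $H_*(C/\mathcal{V})$ have rank one. Their towers are required to lie in $\mathcal{U}$-grading zero and $\mathcal{V}$-grading zero, respectively. A local map is a chain map that preserves the $\mathcal{U}$-grading, is homogeneous in the $\mathcal{V}$-grading, and induces an isomorphism on $H_*(C/\mathcal{U})/\text{torsion}$.

The local equivalence classes form the countable group $\mathfrak{C}$. Every class has a reduced representative. The knot Floer complex gives a homomorphism from the concordance group to $\mathfrak{C}$, whose kernel consists of the knots with $\varepsilon = 0$ and whose image is $\mathcal{CFK}$.

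\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Let $C$ be reduced, of rank $2n+1$. The Bockstein spectral sequences $E_j$ of $C/\mathcal{U}$ and $E_j'$ of $C/\mathcal{V}$ both begin at $C/(\mathcal{U},\mathcal{V})$. For large $N$ they give a layered complex
$$E_{N+1} \lt \cdots \lt E_1 = E_1' \rt_0 \cdots \rt_0 E'_{N+1}$$
of size $n$. This construction preserves tensor products and sends local maps to local morphisms.

Suppose that this layered complex admits a local morphism from $\one$. Then some $v \in E_1$ is a permanent cycle of both spectral sequences and represents the generator of $E_{N+1}$. After passing to a component, $v$ is homogeneous. In a homogeneous basis of $C$, it lifts to homogeneous cycles $v + \mathcal{V}p$ of $C/\mathcal{U}$ and $v + \mathcal{U}q$ of $C/\mathcal{V}$. Since $C$ embeds in $C/\mathcal{U} \oplus C/\mathcal{V}$, the element $v + \mathcal{V}p + \mathcal{U}q$ is a cycle of $C$. It defines a local map $\mathcal{R} \to C$.

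So Lemma~\ref{lem:realize} holds for $\mathfrak{C}$, where $\ell(g)$ is now the least $n$ such that $g$ has a reduced representative of rank $2n+1$. The proofs of Theorems~\ref{thm:straighten} and~\ref{thm:separate}, and the proof of freeness, then apply unchanged. The subgroup $\mathcal{CFK}$ has infinite rank \cite{Hom15}, so both groups are isomorphic to $\Z^\infty$. Finally, the reduced knot Floer complex of $K$ has rank $\dim \widehat{HFK}(K)$, and the statements about $K$ follow as in Corollary~\ref{cor:theta}.
\end{proof}

\end{document}
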